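\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,esint}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\e}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\ag}[1]{\langle#1\rangle}

\begin{document}

\title{The Calabi Problem without Decay on K\"ahler Manifolds\\ Quasi-Isometric to Euclidean Space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We solve the Calabi problem, assuming neither decay nor periodicity, on complete K\"ahler manifolds of bounded geometry with a pluriharmonic quasi-isometry to $\R^d$. These include $\C^n$ and all $\Z^d$-covers of compact K\"ahler manifolds. Under a Dini condition on the large-scale discrepancy of the data, every volume form with the right mean is the volume form of a complete K\"ahler metric of bounded geometry. This metric is unique among those with subquadratic potential. The Dini condition is sharp. We also prove the smooth leafwise Calabi conjecture for flat torus bundles over an arbitrary compact K\"ahler manifold, with no Diophantine condition. The main tool is a large-scale $C^{1,1}$ estimate for the complex Monge--Amp\`ere equation with a right-hand side that is small only in a weak norm.
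\end{abstract}

\tableofcontents

\section{Introduction}

This paper concerns the Calabi problem on a connected, complete, noncompact K\"ahler manifold $(Y,\omega_0)$ of complex dimension $n$. Let $\mu=\omega_0^n$ and $dd^c=i\partial\bar\partial$. Given a K\"ahler form $\omega$ and a positive function $f$, one looks for a solution of
\begin{equation}\label{MA}
(\omega+dd^cu)^n=f\mu
\end{equation}
such that $\omega+dd^cu$ is comparable to $\omega_0$, and hence complete. We make two assumptions on $Y$.

\begin{itemize}
\item[(H1)] $Y$ has bounded geometry. That is, each point is the center of a holomorphic chart onto the unit ball in which $\omega_0$ is comparable to the Euclidean form and has bounded derivatives of each order, uniformly in the point.
\item[(H2)] There is a quasi-isometry $x=(x_1,\dots,x_d):Y\to\R^d$, $d\ge1$, with $dd^cx_j=0$ for all $j$.
\end{itemize}

After multiplying $x$ by a constant, we may suppose that $x(Y)$ meets every ball of radius $1/4$. The simplest example is $\C^n$. More generally, let $Y$ be a connected $\Z^d$-cover of any compact K\"ahler manifold $X$, with the lifted metric. The cover determines $d$ classes in $H^1(X;\R)$. Their harmonic representatives are real parts of closed holomorphic forms, and the primitives of these representatives on $Y$ satisfy (H2). See Remark \ref{blowup} for examples without a group action.

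On compact manifolds, (\ref{MA}) was solved by Yau \cite{Yau}. The only obstruction is the equality of the total volumes. Cheng and Yau \cite{CY} showed that bounded geometry suffices in the noncompact case if a factor $e^{Ku}$, $K>0$, is inserted on the right. Without this factor, the existence theory has been developed for data that decay at infinity; see Delano\"e \cite{Del}, Tian and Yau \cite{TY}, Hein \cite{Hein}, and Chau and Tam \cite{CT}. On asymptotically conical manifolds, Conlon and Hein \cite{CH} allow decay like an arbitrarily small power of the distance. Periodic data reduce to the compact case. For a periodic Monge--Amp\`ere measure on $\C^n$, Hu and Tu \cite{HT} recently classified the weak solutions of two-sided quadratic growth. This is a complex analogue of a theorem of Caffarelli and Li \cite{CL}. We know of no general existence theorem for (\ref{MA}) that covers data of order one that neither decay nor repeat periodically, even on $\C^n$.

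For such data the equality of volumes has to be replaced by an equality of means, together with a rate. Put $Y_r(y)=\{p\in Y:|x(p)-y|<r\}$. For $r\ge1$ define
\begin{equation}\label{weak-norm}
[g]_{y,r}=\sup\Big\{\Big|\int g\zeta\,d\mu\Big|:\ r\int|\nabla\zeta|\,d\mu\le1\Big\},
\qquad
\delta_g(r)=\sup_{y\in\R^d}\inf_{c}\,[g-c]_{y,r},
\end{equation}
where $\zeta$ is Lipschitz with compact support in $Y_r(y)$ and $c$ is constant. The \emph{Dini class} $\D$ consists of the bounded functions $g$ with
\begin{equation}\label{Dini}
\int_1^\infty\delta_g(r)\,\frac{dr}{r}<\infty.
\end{equation}
Each $g\in\D$ has a mean $\ag{g}$ (Lemma \ref{mean}). For a real symmetric $d\times d$ matrix $S$, let
$$
\eta_S=dd^c\big(\tfrac12Sx\cdot x\big),\qquad \omega_S=\omega+\eta_S.
$$
Let $C_b^\infty$ denote the tensors whose covariant derivatives of every order $k\ge0$ are bounded. A K\"ahler form $\omega$ is \emph{admissible} if $\omega\in C_b^\infty$, $\omega\ge c\,\omega_0$ for some $c>0$, and $\omega_S^n/\mu\in\D$ for every $S$. On a $\Z^d$-cover, every K\"ahler form lifted from $X$ is admissible. Our main result is the following.

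\begin{thm}\label{main-1}
Assume {\rm (H1)} and {\rm (H2)}. Let $\omega$ be admissible. Let $f\in\D$ be positive, with $\log f\in C_b^\infty$ and $\ag{f}=\ag{\omega^n/\mu}$. Then (\ref{MA}) has a smooth solution $u$ such that $\widetilde\omega=\omega+dd^cu$ is admissible and
\begin{equation}\label{subquadratic}
u=o(|x|^2)\quad\text{as }|x|\to\infty.
\end{equation}
In particular, $\widetilde\omega$ is complete and has bounded geometry. Any smooth solution $u'$ of (\ref{MA}) that satisfies $\omega+dd^cu'\ge0$ and (\ref{subquadratic}) differs from $u$ by an affine function of $x$.
\end{thm}

By Stokes' theorem, the equality of means is necessary for this conclusion. No smallness is required of $f$. Proposition \ref{examples} shows that $\D$ contains three kinds of bounded functions:
\begin{itemize}
\item those whose averages over cubes converge at a Dini rate, which is the condition used by Burago and Kleiner \cite{BK} for the prescribed Jacobian equation;
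\item those that tend to a constant at a Dini rate, such as $(\log|x|)^{-1-\e}$;
\item on a $\Z^d$-cover, all absolutely convergent sums of Bloch waves, whatever their frequencies.
\end{itemize}
The second theorem says that the rate in (\ref{Dini}) cannot be relaxed, even for decaying data on $\C^n$.

\begin{thm}\label{main-2}
Let $n\ge2$, and let $\kappa:[0,\infty)\to(0,1]$ be nonincreasing with $\int_1^\infty\kappa(s)\,ds/s=\infty$. Then there is $F\in C_b^\infty(\C^n)$ with $|F(z)|\le\kappa(|z|)$ such that $e^F\mu$ is not the volume form of any smooth K\"ahler metric comparable to the Euclidean one. If $s^{1/2}\kappa(s)$ is nondecreasing for $s\ge1$, then also $\delta_{e^F}(r)\le C\kappa(r)$.
\end{thm}

This is a statement about rates. We do not claim that every $f$ for which (\ref{MA}) is solvable belongs to $\D$.

Our last theorem treats quasi-periodic data. Let $Y$ be a connected $\Z^d$-cover of a compact K\"ahler manifold $X$, and let $\varrho:\Z^d\to\T^N$ be a homomorphism with dense image. The flat torus bundle
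$$
M=(Y\times\T^N)/\Z^d,\qquad \gamma\cdot(p,t)=(\gamma p,\,t-\varrho(\gamma)),
$$
is foliated by the images of the complex manifolds $Y\times\{t\}$. On $M$, the operator $dd^c$ acts along the leaves.

\begin{thm}\label{main-3}
Let $\omega$ be any leafwise K\"ahler form that is smooth on $M$. Let $f\in C^\infty(M)$ be positive, with $\int_Mf\mu\,dt=\int_M\omega^n\,dt$. Then there is exactly one leafwise K\"ahler form $\widetilde\omega$, smooth on $M$, such that $\widetilde\omega^n=f\mu$ and $\widetilde\omega-\omega$ lies in the $C^\infty$ closure of $dd^cC^\infty(M)$.
\end{thm}

No arithmetic condition is placed on $\varrho$. The closure cannot be omitted in general, since for $n=1$ the equation is the leafwise Poisson equation, with its usual small divisors. Theorem \ref{main-3} is a nonlinear counterpart, for these foliations, of the leafwise Hodge theorem of \'Alvarez L\'opez and Kordyukov \cite{AK}. In leaf dimension one, the related problem of conformally flattening the leaves of a linear foliation was solved by Ghys \cite{Ghys} for Diophantine slopes and by Glutsyuk \cite{Glu} in general.

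The paper is organized as follows. Section 2 contains the properties of $\D$. The fact that a wave of frequency $\lambda$ contributes $\min\{r|\lambda|,(r|\lambda|)^{-1}\}$ at scale $r$, so that its Dini integral is bounded independently of $\lambda$, was used for linear quasi-periodic equations by Niu, Wang, Xu and Zhuge \cite{NWXZ}.

Section 3 proves the large-scale $C^{1,1}$ estimate. It resembles Savin's small perturbation theorem \cite{Savin}, which Y.~Wang \cite{WangL} applied to the complex Monge--Amp\`ere equation. Here, however, the manifold is curved at unit scale and the right-hand side is not pointwise close to a constant. We therefore work with the divergence structure of the equation. We combine the compactness method of Avellaneda and Lin \cite{AL} with a Dini summation over scales as in \cite{ASm,ASh}. The linearization identity in Lemma \ref{Cacc} also appears in \cite{HT}.

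In Section 4 we insert the factor $\exp(u/T^2)$ in (\ref{MA}). The resulting solutions are nonlinear versions of the approximate correctors of almost-periodic homogenization. As in the linear theory of Shen and Zhuge \cite{SZ}, we first show that they are small at scale $T$, and then pass to smaller scales by the compactness estimate. They need not be bounded uniformly in $T$, so Yau's second-order estimate does not apply directly. The large-scale estimate provides a local barrier that replaces the missing $C^0$ bound. Theorems \ref{main-1}, \ref{main-2} and \ref{main-3} are proved in Sections 5, 6 and 7.

We write $d^c=\frac i2(\bar\partial-\partial)$ and $\psi(x)$ for $\psi\circ x$. Lengths and gradients on $Y$ refer to $\omega_0$. Constants $C,c>0$ may depend on $(Y,\omega_0,x)$, but never on $y$, $r$ or $T$.

\section{The Dini class}

We begin with the geometry of the sets $Y_r(y)$. The functions $x_j$ are harmonic and have bounded oscillation on unit balls, so $dx\in C_b^\infty$. The map $x$ is proper, and
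\begin{equation}\label{volume}
cr^d\le\mu(Y_r(y))\le Cr^d\qquad(r\ge1/2).
\end{equation}
Since $dd^cx_j=0$,
\begin{equation}\label{chain}
dd^c\psi(x)=\sum_{j,k}\psi_{jk}(x)\,dx_j\wedge d^cx_k,\qquad -C|S|\omega_0\le\eta_S\le C|S|\omega_0.
\end{equation}
If $q$ is a polynomial of degree at most two and $r$ is large, then
\begin{equation}\label{poly}
\sup_{B(y,r)}\big(|q|+r|\nabla q|+r^2|D^2q|\big)\le C\sup_{Y_r(y)}|q(x)|.
\end{equation}

Fix $\chi_0\in C_0^\infty(B_1)$ with $0\le\chi_0\le1$ and $\chi_0=1$ on $B_{1/2}$. For a function $v$ on $Y$, set
$$
\bar v(y)=\int v\,\chi_0(x-y)\,d\mu\Big/\int\chi_0(x-y)\,d\mu,\qquad y\in\R^d.
$$
Fix $\nu>1$ with $1/\nu>1-2/\max\{2n,d\}$. For each fixed $R_0\geq1$, the sets $Y_{R_0+1}(y)$ have uniformly bounded diameter. The local Sobolev--Poincar\'e inequality, which holds by (H1), therefore gives
\begin{equation}\label{local}
\sup_{B(y,R_0)}|\nabla\bar v|+\|v-\bar v(y)\|_{L^{q}(Y_{R_0}(y))}\le C\|\nabla v\|_{L^p(Y_C(y))}
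\end{equation}
for $(p,q)=(1,1)$, $(2,2)$ and $(2,2\nu)$, with $C$ depending on $R_0$.

\begin{lem}\label{Sobolev}
If $r\ge1$ and $\zeta$ is Lipschitz with compact support in $Y_r(y)$, then
\begin{equation}\label{Sob}
\int|\zeta|\,d\mu\le Cr\int|\nabla\zeta|\,d\mu,\qquad
\Big(r^{-d}\int|\zeta|^{2\nu}d\mu\Big)^{1/\nu}\le Cr^{2-d}\int|\nabla\zeta|^2d\mu.
\end{equation}
\end{lem}

\begin{proof}
Integrating powers of (\ref{local}) over the center gives
$$
\|\nabla\bar\zeta\|_{L^p(\R^d)}\le C\|\nabla\zeta\|_{L^p(Y)},\qquad
\|\zeta\|_{L^q(Y)}\le C\|\bar\zeta\|_{L^q(\R^d)}+C\|\nabla\zeta\|_{L^p(Y)}.
$$
Apply the Euclidean inequalities to $\bar\zeta$, which is supported in $B(y,r+1)$, and note that $r^{-d/\nu}\le r^{2-d}$.
\end{proof}

By (\ref{Sob}), by testing with $\chi_0((x-y)/r)$, and by Stokes' theorem, respectively,
\begin{equation}\label{basic}
[g]_{y,r}\le C\sup_{Y_r(y)}|g|,\qquad |c|\le C[c]_{y,r},\qquad [d\Phi/\mu]_{y,r}\le\frac Cr\sup_{Y_r(y)}|\Phi|.
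\end{equation}
Here $c$ is a constant and $\Phi$ is a $(2n-1)$-form. Also,
\begin{equation}\label{nest}
s[g]_{z,s}\le r[g]_{y,r}\quad\text{if }B(z,s)\subset B(y,r).
\end{equation}
Thus $r\delta_g(r)$ is nondecreasing. Any function $\delta$ with this property satisfies
\begin{equation}\label{sum}
\sum_{j\ge0}\delta(2^jr)\le2\int_r^\infty\delta(s)\,\frac{ds}s.
\end{equation}

\begin{lem}\label{mean}
For $g\in\D$ there is a unique constant $\ag g$ such that
$$
[g-\ag g]_{y,r}\le C\int_r^\infty\delta_g(s)\,\frac{ds}s\qquad\text{for all }y\in\R^d,\ r\ge1.
$$
It depends linearly on $g$, and $|\ag g|\le\|g\|_\infty$.
\end{lem}

\begin{proof}
Choose $c_j$ with $[g-c_j]_{y,2^jr}\le\delta_g(2^jr)$. By (\ref{basic}) and (\ref{nest}), $|c_j-c_{j+1}|\le C\delta_g(2^{j+1}r)$. So $c_j$ converges, and (\ref{sum}) gives the estimate. The same comparison shows that the limit does not depend on $y$ or $r$. Finally, $\ag g$ is the limit of the averages of $g$ against the weights $\chi_0(x/r)\,d\mu$.
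\end{proof}

\begin{prop}\label{examples}
Let $g$ be bounded.
\begin{itemize}
\item[\rm(a)] Let $D(s)=\sup_Q\big|\fint_{x^{-1}(Q)}g\,d\mu-c\big|$, where $Q$ runs over the half-open coordinate cubes of side $s$. If $\sum_{j\ge0}D(2^j)<\infty$, then $g\in\D$ and $\ag g=c$.
\item[\rm(b)] The same conclusion holds if $|g-c|\le\kappa(|x|)$, where $\kappa$ is nonincreasing and $\int_1^\infty\kappa(s)\,ds/s<\infty$.
\item[\rm(c)] Let $Y$ be a $\Z^d$-cover. Suppose $g(\gamma p)=e^{i\lambda\cdot\gamma}g(p)$ for all $\gamma\in\Z^d$, where $\lambda\in[-\pi,\pi]^d$. Then
$$
\int_1^\infty\delta_g(r)\,\frac{dr}r\le C\|g\|_\infty,
$$
with $C$ independent of $\lambda$. Moreover, $\ag g=0$ if $\lambda\ne0$, and $\ag g=\fint_Xg\,d\mu$ if $\lambda=0$.
\end{itemize}
\end{prop}

\begin{proof}
(a) Let $\zeta$ be a test function in (\ref{weak-norm}), and let $r\le2^J<2r$. Let $\zeta_j$ be obtained by averaging $\bar\zeta$ over the dyadic cubes of side $2^j$. By (\ref{local}) and Poincar\'e's inequality,
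$$
\|\zeta-\zeta_0(x)\|_{L^1(Y)}\le C/r,\qquad
\|\zeta_j-\zeta_{j+1}\|_{L^1(\R^d)}\le C2^j/r,\qquad
\|\zeta_J\|_{L^1(\R^d)}\le C.
$$
If $\psi$ is constant on the dyadic cubes of side $2^j$, then $|\int(g-c)\psi(x)\,d\mu|\le CD(2^j)\|\psi\|_{L^1}$. Hence
\begin{equation}\label{BKbound}
[g-c]_{y,r}\le\frac Cr\Big(\|g\|_\infty+\sum_{j\le J}2^jD(2^j)\Big).
\end{equation}
The right side is summable over dyadic $r$.

(b) In this case $D(2^j)\le C2^{-jd}\big(\|g\|_\infty+\sum_{i=0}^j2^{id}\kappa(2^i)\big)$, which is summable.

(c) If $\lambda=0$, then $D(s)\le C\|g\|_\infty/s$ with $c=\fint_Xg\,d\mu$. So (\ref{BKbound}) gives $\delta_g(r)\le C\|g\|_\infty r^{-1}\log(2r)$.

In general, write $x(\gamma p)=x(p)+b\gamma$, where $b>0$ is the normalizing factor of $x$. Then $g'=e^{-i\lambda\cdot x/b}g$ is periodic. On $Y_r(y)$, the function $g$ differs from $e^{i\lambda\cdot y/b}g'$ by at most $Cr|\lambda|\|g\|_\infty$.

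On the other hand, some generator $\gamma$ satisfies $|1-e^{i\lambda\cdot\gamma}|\ge c|\lambda|$. By (\ref{local}),
$$
\Big|(1-e^{i\lambda\cdot\gamma})\int g\zeta\,d\mu\Big|
=\Big|\int g\,(\zeta-\zeta\circ\gamma^{-1})\,d\mu\Big|
\le C\|g\|_\infty\int|\nabla\zeta|\,d\mu.
$$
Thus $[g]_{y,r}\le C\|g\|_\infty/(r|\lambda|)$, and $\ag g=0$ if $\lambda\neq0$. Altogether,
$$
\delta_g(r)\le C\|g\|_\infty\Big(\frac{\log(2r)}r+\min\Big\{r|\lambda|,\frac1{r|\lambda|}\Big\}\Big).\qedhere
$$
\end{proof}

\begin{rmk}\label{blowup}{\rm
Let $Y$ be the blow-up of $\C^n$, $n\ge2$, at a uniformly discrete set $Z$. Let $\omega_0$ be Euclidean outside small disjoint balls around the points of $Z$, and equal to one fixed model over each ball. The blow-down map $x$ satisfies (H2). For a cube $Q$ of side $s$, the integral of $(\omega_0+\eta_S)^n$ over $x^{-1}(Q)$ is
$$
c_1(S)|Q|+c_2(S)\,\#(Z\cap Q)+O(s^{2n-1}).
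$$
So $\omega_0$ is admissible whenever the density of $Z$ in cubes converges uniformly at a Dini rate.
}\end{rmk}

\section{$C^{1,1}$ estimates at large scale}

Let $\omega$ be a K\"ahler form with $\Lambda^{-1}\omega_0\le\omega\le\Lambda\omega_0$ and $\omega_S^n/\mu\in\D$ for all $S$. Expand
$$
\omega_S^n/\mu=\sum_{|I|\le n}S^Ip_I
$$
as a polynomial in the entries of $S$. Then each $p_I\in\D$, and we put $\delta_\omega=\sum_I\delta_{p_I}$. This section is devoted to the following estimate.

\begin{thm}\label{large-scale}
There are $\theta\in(0,1/16)$, $\e_0\in(0,1)$ and $C$, depending only on $Y$ and $\Lambda$, with the following property. Let $r_k=\theta^kR$ and $K\ge0$, and suppose that
$$
r_K\ge1/\e_0,\qquad\int_{r_K}^\infty\delta_\omega(r)\,\frac{dr}r\le\e_0.
$$
Let $u$ be smooth on $Y_R(y)$, with $\omega+dd^cu\ge0$ and $(\omega+dd^cu)^n=\omega^n+g\mu$. Set $\delta_k=\inf_c[g-c]_{y,r_k}$, and assume that
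$$
E:=R^{-2}\sup_{Y_R(y)}|u|+\sum_{k<K}\delta_k\le\e_0.
$$
Then there is a polynomial $q$ of degree at most two such that $|D^2q|\le CE$, $|\nabla q|\le CER$ on $B(y,r_K)$, and
\begin{equation}\label{excess}
r_K^{-2}\sup_{Y_{r_K}(y)}|u-q(x)|\le C\Big\{2^{-K}E+\sum_{k<K}2^{k-K}\big(\delta_k+E\delta_\omega(r_k)\big)\Big\}\le CE.
\end{equation}
\end{thm}

The proof rests on three lemmas. In them, $Y_r=Y_r(y)$ with $r\ge1$, all forms are smooth, and $\alpha,\beta$ are closed semipositive $(1,1)$-forms on $Y_r$ with $\beta=\alpha+dd^cv$. We write
\begin{equation}\label{Theta}
\Theta=\sum_{j=0}^{n-1}\beta^j\wedge\alpha^{n-1-j},\qquad\text{so that}\qquad\beta^n-\alpha^n=dd^cv\wedge\Theta.
\end{equation}

\begin{lem}\label{Stamp}
Suppose that one of $\alpha,\beta$ is at least $\Lambda^{-1}\omega_0$. Suppose also that $\{v>0\}$ is relatively compact in $Y_r$, and that $\alpha^n-\beta^n\le G\mu$ on this set. Then
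$$
\sup_{Y_r}v\le Cr^2[G]_{y,r}\big(r^{-d}\mu\{v>0\}\big)^{\frac{\nu-1}{2\nu}}.
$$
\end{lem}

\begin{proof}
For $k\ge0$, let $w=(v-k)_+$ and $m(k)=r^{-d}\mu\{v>k\}$. Then
$$
c\int|\nabla w|^2d\mu\le\int dw\wedge d^cw\wedge\Theta=\int w(\alpha^n-\beta^n)\le[G]_{y,r}\,r\int|\nabla w|\,d\mu.
$$
By the Cauchy--Schwarz inequality, $r^{-d}\int|\nabla w|^2d\mu\le Cr^2[G]_{y,r}^2\,m(k)$. Now (\ref{Sob}) gives
$$
m(l)\le\Big(\frac{Cr^2[G]_{y,r}}{l-k}\Big)^{2\nu}m(k)^\nu\qquad(l>k\ge0).
$$
Since $\nu>1$, Stampacchia's iteration \cite[Chapter II, Lemma B.1]{KS} shows that $m$ vanishes at the stated level.
\end{proof}

\begin{lem}\label{Cacc}
Suppose that $\Lambda^{-1}\omega_0\le\alpha\le\Lambda\omega_0$ and $\beta^n-\alpha^n=G\mu$. Suppose that $|v|\le ar^2$ and $\inf_c[G-c]_{y,r}\le a$, where $0<a\le1$. Then
\begin{equation}\label{energy}
[G]_{y,r}\le Ca,\qquad\int_{Y_{r/2}}|\nabla v|^2d\mu\le Ca^2r^{d+2}.
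\end{equation}
Moreover, if $\psi\in C_0^\infty(B_{1/2})$ and $\zeta=\psi((x-y)/r)$, then
\begin{equation}\label{linearize}
\Big|\int\zeta G\,d\mu-n\int v\,dd^c\zeta\wedge\alpha^{n-1}\Big|\le C_\psi\,a^2r^d.
\end{equation}
\end{lem}

\begin{proof}
We use cutoffs $\chi$ that are fixed functions of $(x-y)/r$. By (\ref{chain}), $\pm dd^c\chi\le Cr^{-2}\alpha$. For $1\le j\le n$,
$$
\int\chi\,\beta^j\wedge\alpha^{n-j}=\int(\chi\alpha+v\,dd^c\chi)\wedge\beta^{j-1}\wedge\alpha^{n-j}.
$$
Induction on $j$ with nested cutoffs gives the Chern--Levine--Nirenberg bound
\begin{equation}\label{CLN}
\int_{Y_{3r/4}}\alpha\wedge\Theta\le Cr^d.
\end{equation}

Now take $0\le\chi\le1$, supported in $Y_{3r/4}$ and equal to $1$ on $Y_{r/2}$. By (\ref{CLN}),
$$
\Big|\int\chi G\,d\mu\Big|=\Big|\int v\,dd^c\chi\wedge\Theta\Big|\le Car^d.
$$
If $[G-c]_{y,r}\le2a$, it follows that $|c|\le Ca$. This proves the first part of (\ref{energy}).

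Let $J=\int\chi^2dv\wedge d^cv\wedge\Theta$, so that $\int\chi^2|\nabla v|^2d\mu\le CJ$. Multiply (\ref{Theta}) by $\chi^2v$, integrate by parts, and use the Cauchy--Schwarz inequality. This gives
$$
\begin{aligned}
J&\le\tfrac12J+2\int v^2d\chi\wedge d^c\chi\wedge\Theta+Car\int|\nabla(\chi^2v)|\,d\mu\\
&\le\tfrac12J+Ca^2r^{d+2}+Car^{1+d/2}J^{1/2}.
\end{aligned}
$$
Hence $J\le Ca^2r^{d+2}$, and (\ref{energy}) follows.

Finally, let $\Xi=\sum_{j=0}^{n-2}(n-1-j)\beta^j\wedge\alpha^{n-2-j}$, with $\Xi=0$ if $n=1$. Then
$$
G\mu=n\,dd^cv\wedge\alpha^{n-1}+(dd^cv)^2\wedge\Xi.
$$
Integration by parts gives
$$
\int\zeta\,(dd^cv)^2\wedge\Xi=-\int dv\wedge d^cv\wedge dd^c\zeta\wedge\Xi.
$$
Each product in $\alpha\wedge\Xi$ occurs in $\Theta$. So the last integral is at most $C_\psi r^{-2}J$ in absolute value, which proves (\ref{linearize}).
\end{proof}

Define a symmetric matrix-valued function $A_\alpha$ by
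$$
(A_\alpha)_{jk}\,\mu=n\,dx_j\wedge d^cx_k\wedge\alpha^{n-1}.
$$
Then $n\,\eta_S\wedge\alpha^{n-1}=(A_\alpha:S)\mu$.

\begin{lem}\label{one-step}
There are $\theta\in(0,1/16)$, $\e_1\in(0,1)$ and $C_1$, depending only on $Y$ and $\Lambda$, such that the following holds. In the setting of Lemma \ref{Cacc}, suppose that
$$
r\ge1/\e_1,\qquad a\le\e_1,\qquad\inf_c[G-c]_{y,r}\le\e_1a,\qquad\inf_{\bar A}[A_\alpha-\bar A]_{y,r}\le\e_1,
$$
where $\bar A$ runs over constant matrices. Then there is a polynomial $q$ of degree at most two with
$$
|q|\le C_1ar^2\ \text{ on }B(y,r),\qquad|v-q(x)|\le\tfrac12a(\theta r)^2\ \text{ on }Y_{\theta r}.
$$
\end{lem}

\begin{proof}
Consider a sequence $(\alpha_j,v_j,G_j,y_j,r_j,a_j)$ that satisfies the hypotheses with $1/j$ in place of $\e_1$. Put
$$
w_j=\frac{v_j}{a_jr_j^2},\qquad\xi_j=\frac{x-y_j}{r_j},\qquad\mu_j=r_j^{-d}\mu,\qquad A_j=A_{\alpha_j}.
$$
We shall find a subsequence and a function $V$ such that
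\begin{equation}\label{claim}
\|V\|_{C^3(B_{1/4})}\le C_2,\qquad\sup_{|\xi_j|<1/16}|w_j-V(\xi_j)|\to0,
\end{equation}
where $C_2$ depends only on $Y$ and $\Lambda$.

This suffices. Indeed, the second-order Taylor polynomial $Q$ of $V$ at $0$ satisfies $|Q|\le C_1$ on $B_1$ and $|V-Q|\le C\theta^3$ on $B_\theta$. Fix $\theta$ with $C\theta\le1/4$. The conclusion then holds for large $j$ with $q(z)=a_jr_j^2Q((z-y_j)/r_j)$. So there is no sequence of counterexamples.

\medskip
\emph{Step 1: convergence in $L^2$.} Let $V_j(z)=\bar w_j(y_j+r_jz)$. Then $|V_j|\le1$. By (\ref{energy}) and (\ref{local}), $V_j$ is bounded in $H^1(B_{2/5})$. Pass to a subsequence with $V_j\to V$ in $L^2(B_{2/5})$. For every continuous function $W$ on $\overline{B_1}$,
\begin{equation}\label{L2}
\limsup_{j\to\infty}\int_{|\xi_j|<1/3}|w_j-W(\xi_j)|^2d\mu_j\le C\int_{B_{2/5}}|V-W|^2.
\end{equation}
To see this, note that on $Y_1(y_j+r_jz)$,
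$$
|w_j-W(\xi_j)|\le|w_j-V_j(z)|+|V_j(z)-W(z)|+o(1).
$$
Square, integrate over this set, and then integrate in $z$. The first term contributes $O(r_j^{-2})$, by (\ref{local}) and (\ref{energy}).

\medskip
\emph{Step 2: the limit equation.} By (\ref{volume}), we may assume that $(\xi_j)_*\mu_j\rightharpoonup m\,dz$ in $B_1$, with $c\le m\le C$. Choose constants with
$$
[A_j-\bar A_j]_{y_j,r_j}\le2/j,\qquad[G_j-c_j]_{y_j,r_j}\le2a_j/j.
$$
By (\ref{basic}) and (\ref{energy}), $|\bar A_j|+|c_j|/a_j\le C$. So we may assume that $\bar A_j\to\bar A$ and $c_j/a_j\to\bar c$. For $\psi\in C_0^\infty(B_1)$, we obtain
\begin{equation}\label{weak-limits}
\int\psi(\xi_j)A_j\,d\mu_j\to\bar A\int\psi m,\qquad
a_j^{-1}\int\psi(\xi_j)G_j\,d\mu_j\to\bar c\int\psi m.
\end{equation}

The matrix $\bar A$ is symmetric, and we claim that $\bar A\ge cI$. Let $b$ be a unit vector and $z\in\R^d$. The function $b\cdot(x-z)$ is greater than $1$ on $Y_1(z+2b)$ and less than $-1$ on $Y_1(z-2b)$. Therefore (\ref{local}) gives $\int_{Y_C(z)}|\nabla(b\cdot x)|^2d\mu\ge c$. Since $A_jb\cdot b\ge c|\nabla(b\cdot x)|^2$, the claim follows from (\ref{weak-limits}).

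Next, each form $d^cx_k\wedge\alpha_j^{n-1}$ is closed. By Stokes' theorem, $\int A_j(\nabla\psi)(\xi_j)\,d\mu_j=0$. In the limit, $\bar A\int m\nabla\psi=0$ for all $\psi$. Thus $m$ is constant.

Divide (\ref{linearize}) by $a_jr_j^d$. For $\psi\in C_0^\infty(B_{1/3})$, this gives
$$
\int w_j\,A_j:(D^2\psi)(\xi_j)\,d\mu_j=a_j^{-1}\int\psi(\xi_j)G_j\,d\mu_j+O(a_j).
$$
Use (\ref{L2}) to replace $w_j$ by $W(\xi_j)$, where $W$ is smooth and close to $V$ in $L^2$. Then (\ref{weak-limits}) yields
$$
\bar A:D^2V=\bar c\quad\text{in }B_{1/3}.
$$
Since $|V|\le1$ and $|\bar c|\le C$, the first part of (\ref{claim}) follows from interior regularity. Apply (\ref{L2}) once more, with $W=V$ on $B_{1/4}$ and $W$ close to $V$ in $L^2(B_{2/5})$. We get
\begin{equation}\label{L2-strong}
\int_{|\xi_j|<1/4}|w_j-V(\xi_j)|^2d\mu_j\to0.
\end{equation}

\medskip
\emph{Step 3: uniform convergence.} Choose a smooth $\phi\ge0$ with $\phi=0$ on $B_{1/16}$ and $\phi=2$ outside $B_{1/8}$. For $s>0$, define on $Y_{r_j/4}(y_j)$
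$$
v_j^\pm=a_jr_j^2\big\{\pm(w_j-V(\xi_j))-\phi(\xi_j)-s\big\},\qquad
\alpha_j^\pm=\alpha_j+a_jr_j^2\,dd^c\big((V\pm\phi)(\xi_j)\big).
$$
Then $\{v_j^\pm>0\}\subset Y_{r_j/8}(y_j)$. By (\ref{chain}), $\alpha_j^\pm=\alpha_j+O(a_j)$, so $\alpha_j^\pm\ge\alpha_j/2$ for large $j$. With $\beta_j=\alpha_j+dd^cv_j$, we have
$$
\beta_j=\alpha_j^++dd^cv_j^+,\qquad\alpha_j^-=\beta_j+dd^cv_j^-.
$$
By (\ref{energy}), (\ref{basic}) and (\ref{nest}),
$$
\big[\big((\alpha_j^\pm)^n-\beta_j^n\big)/\mu\big]_{y_j,r_j/4}\le Ca_j.
$$
Also, $\mu_j\{v_j^\pm>0\}\to0$ by (\ref{L2-strong}). Lemma \ref{Stamp} gives $\sup v_j^\pm\le o(a_jr_j^2)$. Since $s>0$ is arbitrary, this proves (\ref{claim}).
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{large-scale}]
We may assume $E>0$. Take $\theta,\e_1$ from Lemma \ref{one-step}, with $2\Lambda$ in place of $\Lambda$. Start with $q_0=0$ and $a_0=E$. Suppose we have found polynomials $q_i$ and numbers $a_i$ for $i\le k<K$, with
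$$
|u-q_i(x)|\le a_ir_i^2\quad\text{on }Y_{r_i}(y).
$$
Set
$$
S_k=D^2q_k,\qquad\hat a_k=a_k+\e_1^{-1}\big(\delta_k+|S_k|\delta_\omega(r_k)\big),\qquad\Sigma_k=\sum_{i\le k}\hat a_i.
$$

We apply Lemma \ref{one-step} with $\alpha=\omega_{S_k}$, $v=u-q_k(x)$ and $a=\hat a_k$. Here $G=g-\sum_{|I|\ge1}S_k^Ip_I$, and the entries of $A_\alpha$ are the derivatives of $\omega_S^n/\mu$ at $S=S_k$. If $|S_k|\le1$, it follows that
$$
\inf_c[G-c]_{y,r_k}\le\e_1\hat a_k,\qquad\inf_{\bar A}[A_\alpha-\bar A]_{y,r_k}\le C\delta_\omega(r_k)\le C\e_0.
$$
So the lemma applies as long as $\e_0$, $|S_k|$ and $\hat a_k$ are small enough. It produces $q_{k+1}$, with $a_{k+1}=\hat a_k/2$ and
\begin{equation}\label{increment}
|q_{k+1}-q_k|\le C_1\hat a_kr_k^2\quad\text{on }B(y,r_k).
\end{equation}

We check that the smallness persists. By (\ref{increment}) at the earlier steps, $|S_i|\le C\Sigma_{k-1}$ for $i\le k$, where $\Sigma_{-1}=0$. By (\ref{sum}), $\sum_{i\le K}\delta_\omega(r_i)\le2\e_0$. Therefore
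$$
\Sigma_k\le E+\tfrac12\Sigma_{k-1}+\e_1^{-1}\big(E+C\e_0\Sigma_{k-1}\big)\le2E/\e_1+\tfrac34\Sigma_{k-1}
$$
if $\e_0$ is small. Thus $\Sigma_k\le8E/\e_1$ and $|S_k|\le CE$. After decreasing $\e_0$ once more, the induction continues up to $K$.

Take $q=q_K$. The bounds on $D^2q$ and $\nabla q$ follow by summing the corresponding consequences of (\ref{increment}). The recursion $a_{k+1}\le\frac12a_k+C(\delta_k+E\delta_\omega(r_k))$ gives (\ref{excess}).
\end{proof}

\section{Estimates of approximate correctors}

Let $\omega$ and $f$ be as in Theorem \ref{main-1}. Fix a function $\delta\ge\delta_f+\delta_\omega$ such that $r\delta(r)$ is nondecreasing and
$$
\tau(r):=\int_r^\infty\delta(s)\,\frac{ds}s<\infty.
$$
In this section, constants depend on $\omega$ and $f$ only through $\delta$, the lower bound for $\omega$, and the $C_b^\infty$ bounds for $\omega$ and $\log f$.

We use the following theorem of Cheng and Yau \cite[Section 4]{CY}. On a complete K\"ahler manifold $(Y,\omega)$ of bounded geometry, for $F\in C_b^\infty$ and $K>0$, the equation $(\omega+dd^cu)^n=e^{Ku+F}\omega^n$ has a unique solution $u\in C_b^\infty$ with $\omega+dd^cu$ comparable to $\omega$.

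For $T\ge1$, the \emph{approximate corrector} $u_T$ is the solution so obtained of
\begin{equation}\label{approx}
\omega_T^n=e^{h_T}f\mu,\qquad\omega_T=\omega+dd^cu_T,\qquad h_T=T^{-2}u_T.
\end{equation}
The maximum principle gives $\|h_T\|_\infty\le C_*$ for some $C_*\ge1$.

\begin{thm}\label{uniform}
There is $T_*$ such that, for $T\ge T_*$, we have $\omega_T\ge c\,\omega_0$ and the forms $\omega_T$ are bounded in $C_b^\infty$, uniformly in $T$.
\end{thm}

We first estimate $u_T$ at scale $T$, and then at all smaller scales down to a fixed one.

\begin{lem}\label{top}
For all sufficiently small $b>0$ and all $T\ge1$,
$$
\|h_T\|_\infty\le Cb+C\tau(T)/b.
$$
In particular, $\|h_T\|_\infty\to0$ as $T\to\infty$.
\end{lem}

\begin{proof}
Let $g_0=f-\omega^n/\mu$. Since $\ag{g_0}=0$, Lemma \ref{mean} gives $[g_0]_{y,r}\le C\tau(r)$. Fix $p\in Y$, and put $y=x(p)$ and $r=2T\sqrt{C_*/b}$. For a large constant $L$, and $b\le1/L$, consider
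$$
v^\pm=\pm u_T-b|x-y|^2-LbT^2.
$$
The sets $\{v^\pm>0\}$ are relatively compact in $Y_r(y)$. We have
$$
\omega_T=\omega_{2bI}+dd^cv^+,\qquad\omega_{-2bI}=\omega_T+dd^cv^-,
$$
and $\omega_{\pm2bI}\ge\omega/2$ for small $b$. On $\{v^+>0\}$ we have $e^{h_T}\ge1+Lb$, so
$$
\omega_{2bI}^n-\omega_T^n\le\omega^n+Cb\mu-(1+Lb)f\mu\le-g_0\mu.
$$
On $\{v^->0\}$ we have $e^{h_T}\le1-Lb/2$, so
$$
\omega_T^n-\omega_{-2bI}^n\le(1-Lb/2)f\mu-\omega^n+Cb\mu\le g_0\mu.
$$
Both inequalities hold once $L\inf f\ge2C$. Lemma \ref{Stamp} gives $v^\pm(p)\le Cr^2\tau(T)$, which is the assertion.
\end{proof}

Below, $\ell$ ranges over affine functions and $q$ over polynomials of degree at most two. Let $\theta$ be as in Theorem \ref{large-scale}, define $\vartheta>0$ by $\theta^\vartheta=1/2$, and set
$$
\e(r)=\sum_{j\ge1}2^{-j}\delta(\theta^{-j}r).
$$

\begin{lem}\label{scales}
There are $\sigma\in(0,1)$, $r_*$ and $T_*$ such that, for $T\ge T_*$, $r_*\le r\le\sigma T$ and $y\in\R^d$,
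\begin{align}
\inf_\ell\sup_{Y_r(y)}|u_T-\ell(x)|&\le Cr^2\big(\|h_T\|_\infty+\tau(r)\big),\label{affine}\\
\inf_q\sup_{Y_r(y)}|u_T-q(x)|&\le Cr^2\big((r/T)^\vartheta+\e(r)\big).\label{quadratic}
\end{align}
\end{lem}

\begin{proof}
Choose $K\ge0$ such that $R=\theta^{-K}r\in(\theta\sigma T,\sigma T]$. We apply Theorem \ref{large-scale} with $g=e^{h_T}f-\omega^n/\mu$. Its conditions on $r_K=r$ hold if $r_*$ is large. Freezing the factor $e^{h_T}$ at one point and using (\ref{basic}), we find
$$
\delta_k\le C\delta(r_k)+CT^{-2}\osc_{Y_{r_k}(y)}u_T.
$$

Let $E_k=R^{-2}\sup_{Y_R(y)}|u_T|+\sum_{i<k}\delta_i$ for $k\le K$. If $E_k\le\e_0$, then Theorem \ref{large-scale}, with $k$ in place of $K$, bounds this oscillation by $CE_kRr_k$. Hence
\begin{equation}\label{delta-k}
\delta_k\le C\delta(r_k)+C_3\sigma^2\theta^kE_k.
\end{equation}
Summing these bounds gives, for $k<K$,
$$
E_{k+1}\le E_*+2C_3\sigma^2E_k,\qquad E_*:=(\theta\sigma)^{-2}\|h_T\|_\infty+C\tau(r).
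$$
Fix $\sigma$ with $4C_3\sigma^2\le1$. By Lemma \ref{top}, we may then choose $r_*$ and $T_*$ so that $2E_*\le\e_0$. Since $E_0\le E_*$, induction gives $E_k\le2E_*$ for all $k\le K$.

Now (\ref{affine}) follows from (\ref{excess}) and the bound $|D^2q|\le CE_K$. For (\ref{quadratic}), insert (\ref{delta-k}) into (\ref{excess}) and use
$$
\sum_{k<K}2^{k-K}\theta^k\le C2^{-K}\le C(r/T)^\vartheta.\qedhere
$$
\end{proof}

We enlarge $r_*$, if necessary, so that (\ref{poly}) holds for $r\ge r_*$.

\begin{proof}[\bf Proof of Theorem \ref{uniform}]
Fix $b>0$ with $\omega_{-2bI}\ge\omega/2$. By (\ref{affine}) and Lemma \ref{top}, we can fix $r_0\ge r_*$ with $br_0^2\ge1$, and enlarge $T_*$, so that the following holds. For each $y$ and each $T\ge T_*$, there is an affine $\ell$ with
\begin{equation}\label{flat}
|u_T-\ell(x)|\le br_0^2/4\quad\text{on }Y_{r_0}(y).
\end{equation}

Write $\Delta_T=\tr_{\omega_T}dd^c$. The Aubin--Yau inequality (see \cite[Chapter 3]{Sz}) states that
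$$
\Delta_T\log\tr_\omega\omega_T\ge-\frac{\tr_\omega\operatorname{Ric}(\omega_T)}{\tr_\omega\omega_T}-C\tr_{\omega_T}\omega,
$$
where $C$ depends on the curvature of $\omega$. By (\ref{approx}),
$$
\operatorname{Ric}(\omega_T)=\operatorname{Ric}(\omega_0)-dd^c\log f-T^{-2}(\omega_T-\omega)\le C\omega.
$$
Since $(\tr_\omega\omega_T)^{-1}\le\tr_{\omega_T}\omega$, we obtain
\begin{equation}\label{AY}
\Delta_T\log\tr_\omega\omega_T\ge-C_4\tr_{\omega_T}\omega.
\end{equation}

The number $m=\sup_Y\log\tr_\omega\omega_T$ is finite. Choose $p$ at which $\log\tr_\omega\omega_T>m-1$, and let $y=x(p)$. With $\ell$ as in (\ref{flat}) and $L=2C_4+2$, define on the compact set $\overline{Y_{r_0}(y)}$
$$
w=u_T-\ell(x)+b|x-y|^2,\qquad H=\log\tr_\omega\omega_T-Lw.
$$
We have $w(p)\le br_0^2/4$, whereas $w\ge3br_0^2/4$ on the boundary. Since $Lbr_0^2/2\ge1$, the value $H(p)$ exceeds all boundary values of $H$. So $H$ has its maximum at an interior point $p'$.

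Now $dd^cw=\omega_T-\omega_{-2bI}\le\omega_T-\omega/2$. Together with (\ref{AY}), this gives, at $p'$,
$$
0\ge\Delta_TH\ge\tr_{\omega_T}\omega-Ln.
$$
The ratio $\omega_T^n/\omega^n$ is bounded above and below, so $\tr_\omega\omega_T(p')\le C$. As $|w|\le2br_0^2$, the inequality $H(p)\le H(p')$ implies $m\le C$. Hence $c\,\omega_0\le\omega_T\le C\omega_0$.

For higher derivatives, work in a chart of fixed size around any point $p$, and use (\ref{flat}) with $y=x(p)$. Write $\omega=dd^c\phi$, with all derivatives of $\phi$ uniformly bounded. Then $U=\phi+u_T-\ell(x)$ is bounded and plurisubharmonic, and its Laplacian is bounded. The function $h_T$ is bounded, and so is its Laplacian. Thus $\det(U_{j\bar k})$ is bounded below and is bounded in $C^1$ on a smaller ball.

Under these conditions, the Evans--Krylov estimate in the form of \cite{WangR} gives a uniform interior bound for $U$ in $C^{2,s}$ for some $s>0$. Schauder estimates, applied in turn to $h_T$ and to the derivatives of $U$, give the remaining bounds.
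\end{proof}

\section{Existence and uniqueness}

This section contains the proof of Theorem \ref{main-1}. The order of the steps matters: we prove that $\widetilde\omega$ is admissible, and then use it as the background form in Theorem \ref{large-scale} to obtain uniqueness.

\begin{proof}[\bf Proof of Theorem \ref{main-1}]
\emph{Step 1: existence.} Let $s_i=2^ir_*$. Let $\ell_{T,i}$ satisfy the bound in (\ref{affine}) on $Y_{s_i}(0)$, and put $U_T=u_T-\ell_{T,0}(x)$. Comparing consecutive $\ell_{T,i}$ by means of (\ref{poly}), we obtain
\begin{equation}\label{growth}
\sup_{Y_{s_J}(0)}|U_T|\le Cs_J\sum_{i\le J}s_i\big(\|h_T\|_\infty+\tau(s_i)\big)\qquad\text{if }s_J\le\sigma T.
\end{equation}
Also, $dd^cU_T=\omega_T-\omega$ is bounded in $C_b^\infty$ by Theorem \ref{uniform}. So, along a sequence $T\to\infty$, the functions $U_T$ converge in $C^\infty_{\rm loc}$ to some $u$.

By Lemma \ref{top}, $u$ solves (\ref{MA}). The form $\widetilde\omega=\omega+dd^cu$ lies in $C_b^\infty$ and satisfies $\widetilde\omega\ge c\,\omega_0$. Since $\tau(s_i)\to0$, estimate (\ref{growth}) gives (\ref{subquadratic}).

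\medskip
\emph{Step 2: admissibility.} Let $T\to\infty$ in Lemma \ref{scales}. For all $y$ and $i$, we get a polynomial $q_{y,i}$ of degree at most two with
\begin{equation}\label{q-yi}
|u-q_{y,i}(x)|\le Cs_i^2\,\e(s_i)\quad\text{on }Y_{s_i}(y),\qquad|D^2q_{y,i}|\le C.
\end{equation}
The second bound comes from (\ref{affine}) and (\ref{poly}). By (\ref{sum}), $\sum_i\e(s_i)\le2\tau(r_*)$.

Let $p\in Y_{s_J}(y)$ and $z=x(p)$. Near $p$, the function $u-q_{z,0}(x)$ and its Laplacian are bounded. So its gradient at $p$ is bounded. Compare consecutive members of the chain
$$
q_{z,0},\ q_{z,1},\ \dots,\ q_{z,J},\ q_{y,J+1},
$$
using (\ref{q-yi}) and (\ref{poly}). With $v=u-q_{y,J+1}(x)$, this gives
$$
s_J^{-1}\sup_{Y_{s_J}(y)}|\nabla v|\le\e'_J:=Cs_J^{-1}\Big(1+\sum_{i\le J+1}s_i\,\e(s_i)\Big).
$$
Note that $\sum_J\e'_J<\infty$.

Fix $S$, and let $S'=D^2q_{y,J+1}$. Then $\widetilde\omega+\eta_S=\omega_{S+S'}+dd^cv$. Hence
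$$
(\widetilde\omega+\eta_S)^n-\omega_{S+S'}^n=d(d^cv\wedge\Theta'),
$$
where $\Theta'$ is closed and bounded by a constant $C_S$. By (\ref{basic}), the function $g=(\widetilde\omega+\eta_S)^n/\mu$ satisfies
$$
\delta_g(s_J)\le C_S\big(\e'_J+\delta(s_J)\big).
$$
This is summable in $J$, and $r\delta_g(r)$ is nondecreasing. So $g\in\D$, and $\widetilde\omega$ is admissible.

\medskip
\emph{Step 3: uniqueness.} Let $u'$ be as in the statement. Apply Theorem \ref{large-scale} to $u'-u$, with background form $\widetilde\omega$, center $y=0$ and $g=0$. Fix a large $r$, and let $R=\theta^{-K}r$ with $K\to\infty$. By (\ref{subquadratic}),
$$
E=R^{-2}\sup_{Y_R(0)}|u'-u|\to0.
$$
The theorem gives $\inf_\ell\sup_{Y_r(0)}|u'-u-\ell(x)|\le CEr^2$. So $u'-u$ is an affine function of $x$ on $Y_r(0)$. This holds for every large $r$, and by (\ref{poly}) the affine function does not depend on $r$.
\end{proof}

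\begin{rmk}\label{stability}{\rm
Suppose that $(\omega^j,f^j)\to(\omega,f)$ in $C^\infty_{\rm loc}$, and that all these pairs satisfy the hypotheses of Section 4 with the same bounds and the same $\delta$. If $T_j\to\infty$, then the corresponding forms $\omega^j_{T_j}$ converge to $\widetilde\omega$ in $C^\infty_{\rm loc}$. Indeed, Step 1 applies to every subsequence, and Step 3 identifies the limit.
}\end{rmk}

\section{Sharpness of the Dini condition}

Here we prove Theorem \ref{main-2}. Write $z=(w,z')\in\C\times\C^{n-1}$. The idea is to choose $F$ so that each dyadic scale pushes the metric coefficient in the $w$-direction the same way, whatever the metric may be.

\begin{proof}[\bf Proof of Theorem \ref{main-2}]
Choose a smooth radial function $\phi$ on $\C$ such that $\phi=\log|w|$ for $|w|\ge1$, and such that $m=\phi_{w\bar w}$ is nonnegative and supported in $\{1/2\le|w|\le1\}$. For $j\ge1$, let
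$$
\chi_j(w)=\phi(w)-\phi(2^{-j}w)-j\log2.
$$
Then $\chi_j$ is supported in $\{|w|\le2^j\}$, and $|\chi_j|\le C_5j$ for some $C_5\ge1$. Its derivatives of each positive order are bounded uniformly in $j$. Let $\psi\in C_0^\infty(\{1<|z'|<2\})$ be nonzero, with $0\le\psi\le1$.

For each fixed $j$, the series $\sum_k\kappa(2^{k+j+2})$ diverges. So we can choose integers $j_k\ge1$, nondecreasing and tending slowly to infinity, such that
$$
a_k=\frac{\kappa(2^{k+j_k+2})}{C_5j_k}\quad\text{satisfies}\quad\sum_{k\ge1}a_k=\infty.
$$
Define
$$
F=\sum_{k\ge1}F_k,\qquad F_k=a_k\,\chi_{j_k}(2^{-k}w)\,\psi(2^{-k}z').
$$
The supports of the $F_k$ are disjoint, and $|z|\le2^{k+j_k+2}$ on the $k$-th one. Thus $F\in C_b^\infty$ and $|F|\le\kappa(|z|)$.

Suppose that a K\"ahler metric $g=(g_{j\bar k})$ satisfies $\det g=e^F$ and $\Lambda^{-1}I\le g\le\Lambda I$. Its K\"ahler form is closed, so
$$
\mathcal L=e^Fg^{j\bar k}\partial_j\partial_{\bar k}
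$$
is a real, symmetric, uniformly elliptic operator in divergence form on $\R^{2n}$. Apply $\partial_w\partial_{\bar w}$ to $\log\det g=F$. By the concavity of $\log\det$ and the K\"ahler condition,
\begin{equation}\label{subsol}
\mathcal L\,g_{1\bar1}\ge e^FF_{w\bar w}.
\end{equation}

Let $D_N=\{|w|<2^{N+j_N+1},\ |z'|<2^{N+1}\}$. This domain contains the supports of $F_1,\dots,F_N$ and misses all the others. Let $\Gamma_N$ be the Green function of $-\mathcal L$ in $D_N$ with pole at $0$. Since $2n\ge4$, \cite[Theorem 1.1]{GW} gives
$$
0\le\Gamma_N\le C|z|^{2-2n}\ \text{ in }D_N,\qquad\Gamma_N\ge c|z|^{2-2n}\ \text{ for }|z|\le2^N,
$$
with constants independent of $N$. By (\ref{subsol}) and the maximum principle,
\begin{equation}\label{Green}
\int_{D_N}\Gamma_N\,e^FF_{w\bar w}\le\sup_{\partial D_N}g_{1\bar1}-g_{1\bar1}(0)\le\Lambda.
\end{equation}

On the other hand,
$$
(F_k)_{w\bar w}=a_k\,\psi(2^{-k}z')\Big\{4^{-k}m(2^{-k}w)-4^{-k-j_k}m(2^{-k-j_k}w)\Big\}.
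$$
This is a difference of two nonnegative terms, each with integral $c_0a_k2^{k(2n-2)}$ for a fixed $c_0>0$. The first is supported in $\{|z|\le2^{k+2}\}$, and the second in $\{|z|\ge2^{k+j_k-1}\}$. So the left side of (\ref{Green}) is at least
$$
c\sum_{k\le N-2}a_k-C\sum_{k\le N}a_k\,2^{-j_k(2n-2)}.
$$
Since $a_k\le1$, $j_k\to\infty$ and $\sum a_k=\infty$, this tends to infinity with $N$. This contradicts (\ref{Green}).

Finally, suppose that $s^{1/2}\kappa(s)$ is nondecreasing for $s\geq1$. Then $\kappa(s)\le C\kappa(r)(r/s)^{1/2}$ for $0<s\le r$ and $r\ge1$. The Sobolev inequality $\|\zeta\|_{2n/(2n-1)}\le C\|\nabla\zeta\|_1$ gives
$$
[e^F-1]_{y,r}\le\frac Cr\big\|\kappa(|\cdot|)\big\|_{L^{2n}(B(0,r))}\le C\kappa(r).\qedhere
$$
\end{proof}

\section{Flat torus bundles}

To prove Theorem \ref{main-3}, we apply Theorem \ref{main-1} on every leaf and then establish regularity across the leaves. We regard $\omega$ and $f$ as equivariant families $\omega^t,f^t$ on $Y$, smooth in $t\in\T^N$. Integrals over $M$ may be computed over the product of $\T^N$ with a fundamental domain in $Y$. Stokes' theorem gives $\int_Md\Phi\,dt=0$ for every smooth leafwise $(2n-1)$-form $\Phi$.

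\begin{lem}\label{continuity}
The leafwise approximate correctors define functions $u_T\in C^\infty(M)$. For large $T$, the forms $\omega_T$ are uniformly comparable to $\omega_0$, and their leafwise derivatives of each order are uniformly bounded. As $T\to\infty$, they converge uniformly on $M$ to a form $\widetilde\omega$ with $\widetilde\omega^n=f\mu$.
\end{lem}

\begin{proof}
Any $g\in C^\infty(M)$ has an expansion
$$
g(p,t)=\sum_{k\in\Z^N}g_k(p)e^{2\pi ik\cdot t},\qquad
g_k(\gamma p)=e^{2\pi ik\cdot\varrho(\gamma)}g_k(p),\qquad\sum_k\|g_k\|_\infty<\infty.
$$
By Proposition \ref{examples}(c), $\sum_k\delta_{g_k}$ is a Dini majorant for $\delta_{g(\cdot,t)}$ that does not depend on $t$. Since $\varrho$ has dense image, only $g_0$ has trivial character. So $\ag{g(\cdot,t)}$ is the average of $g$ over $M$, for every $t$.

Apply this to $f$ and to the coefficients $p_I$. All the pairs $(\omega^t,f^t)$ then satisfy the hypotheses of Section 4, with the same bounds and the same $\delta$. Theorem \ref{uniform} gives the leafwise estimates.

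For fixed $T$, the linearization of (\ref{approx}) is $\Delta_T-T^{-2}$. By the maximum principle and Schauder estimates, it is an isomorphism $C_b^{k+2,1/2}(Y)\to C_b^{k,1/2}(Y)$ for every $k$. The implicit function theorem shows that $u_T$ is smooth in $t$. It is equivariant by uniqueness. Thus $u_T\in C^\infty(M)$.

Let $\widetilde\omega^t$ be the solution on the leaf $t$ given by Theorem \ref{main-1}. If $t_j\to t$ and $T_j\to\infty$, then $\omega^{t_j}_{T_j}\to\widetilde\omega^t$ locally uniformly on $Y$, by Remark \ref{stability}. Since $M$ is compact, it follows that
$$
\sup_M|\omega_T-\omega_{T'}|\to0\quad\text{as }T,T'\to\infty.\qedhere
$$
\end{proof}

\begin{lem}\label{transverse}
Let $s\ge1$, and let $\partial=\partial/\partial t_l$ for some $l$. Then $\|\partial^s\omega_T\|_{L^2(M)}$ stays bounded as $T\to\infty$.
\end{lem}

\begin{proof}
Let $v\in C^\infty(M)$. For $n\ge2$ we have $\int_M(dd^cv)^2\wedge\omega_T^{n-2}\,dt=0$. This gives the equality in
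$$
\int_M|dd^cv|_{\omega_T}^2\,\omega_T^n\,dt=\int_M(\Delta_Tv)^2\,\omega_T^n\,dt\le\int_M(\Delta_Tv-T^{-2}v)^2\,\omega_T^n\,dt,
$$
which is trivial for $n=1$. The inequality holds because $\int_Mv\,\Delta_Tv\,\omega_T^n\,dt\le0$.

Take $v=\partial^su_T$, and differentiate the logarithm of (\ref{approx}) $s$ times. We get
$$
\Delta_Tv-T^{-2}v=\partial^s\log f-\tr_{\omega_T}\partial^s\omega-\mathcal R,\qquad
|\mathcal R|\le C\sum|\partial^{i_1}\omega_T|\cdots|\partial^{i_j}\omega_T|.
$$
The sum is over positive integers with $i_1+\dots+i_j=s$ and $j\ge2$. Therefore
\begin{equation}\label{Hs}
\|\partial^s\omega_T\|_{L^2}\le C+C\|\mathcal R\|_{L^2}.
\end{equation}

Let $0<\e<1$. By Lemma \ref{continuity}, there is $T_1$ such that $\sup_M|\omega_T-\omega_{T_1}|\le\e$ for $T\ge T_1$. Put $Z=\|\partial^s(\omega_T-\omega_{T_1})\|_{L^2}$, which is finite. On the circle, the Gagliardo--Nirenberg inequality \cite[Section 12]{Ham} reads
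$$
\int|\partial^i\Psi|^{2s/i}\le C\|\Psi\|_\infty^{2s/i-2}\int|\partial^s\Psi|^2\qquad(1\le i<s).
$$
Apply it to $\Psi=\omega_T-\omega_{T_1}$ in the variable $t_l$, and integrate over the other variables. This gives
$$
\|\partial^i\omega_T\|_{L^{2s/i}}\le C\e^{1-i/s}Z^{i/s}+C',
$$
where $C'$ may depend on $T_1$, but $C$ does not.

Every product in the bound for $\mathcal R$ has at least two factors. So H\"older's inequality and (\ref{Hs}) yield
$$
Z\le C\e Z+C'\big(1+Z^{1-1/s}\big).
$$
Choose $\e$ with $C\e\le1/2$. Then $Z$ is bounded independently of $T\ge T_1$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{main-3}]
In a product chart, Lemmas \ref{continuity} and \ref{transverse} bound in $L^2$ the derivatives of $\omega_T$ of any given order in each single coordinate direction. After multiplying by a cutoff, Plancherel's theorem bounds the mixed derivatives as well. So, for each $s$, the forms $\omega_T$ stay bounded in $H^s(M)$ as $T\to\infty$. Hence
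$$
\omega+dd^cu_T\to\widetilde\omega\quad\text{in }C^\infty(M),
$$
which proves existence.

Let $\omega'$ be another solution. Then $\omega'-\widetilde\omega$ is a limit of leafwise exact forms, so
$$
\int_M\omega'\wedge\widetilde\omega^{n-1}\,dt=\int_M\widetilde\omega^n\,dt.
$$
The two volume forms are equal. By the arithmetic--geometric mean inequality, $\omega'\wedge\widetilde\omega^{n-1}\ge\widetilde\omega^n$ pointwise, with equality only where $\omega'=\widetilde\omega$. Thus $\omega'=\widetilde\omega$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AK} J.A. \'Alvarez L\'opez and Yu.A. Kordyukov, \emph{Long time behavior of leafwise heat flow for Riemannian foliations}, Compositio Math. \textbf{125} (2001), 129--153.

\bibitem{ASh} S.N. Armstrong and Z. Shen, \emph{Lipschitz estimates in almost-periodic homogenization}, Comm. Pure Appl. Math. \textbf{69} (2016), 1882--1923.

\bibitem{ASm} S.N. Armstrong and C.K. Smart, \emph{Quantitative stochastic homogenization of convex integral functionals}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{49} (2016), 423--481.

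\bibitem{AL} M. Avellaneda and F. Lin, \emph{Compactness methods in the theory of homogenization}, Comm. Pure Appl. Math. \textbf{40} (1987), 803--847.

\bibitem{BK} D. Burago and B. Kleiner, \emph{Rectifying separated nets}, Geom. Funct. Anal. \textbf{12} (2002), 80--92.

\bibitem{CL} L. Caffarelli and Y.Y. Li, \emph{A Liouville theorem for solutions of the Monge--Amp\`ere equation with periodic data}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{21} (2004), 97--120.

\bibitem{CT} A. Chau and L.-F. Tam, \emph{On a modified parabolic complex Monge--Amp\`ere equation with applications}, arXiv:0910.4426.

\bibitem{CY} S.-Y. Cheng and S.-T. Yau, \emph{On the existence of a complete K\"ahler metric on non-compact complex manifolds and the regularity of Fefferman's equation}, Comm. Pure Appl. Math. \textbf{33} (1980), 507--544.

\bibitem{CH} R.J. Conlon and H.-J. Hein, \emph{Asymptotically conical Calabi--Yau manifolds, I}, Duke Math. J. \textbf{162} (2013), 2855--2902.

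\bibitem{Del} Ph. Delano\"e, \emph{Extending Calabi's conjecture to complete noncompact K\"ahler manifolds which are asymptotically $\C^n$, $n>2$}, Compositio Math. \textbf{75} (1990), 219--230.

\bibitem{Ghys} \'E. Ghys, \emph{Sur l'uniformisation des laminations paraboliques}, in Integrable Systems and Foliations, Progr. Math. \textbf{145}, Birkh\"auser, 1997, 73--91.

\bibitem{Glu} A. Glutsyuk, \emph{Simultaneous metric uniformization of foliations by Riemann surfaces}, Comment. Math. Helv. \textbf{79} (2004), 704--752.

\bibitem{GW} M. Gr\"uter and K.-O. Widman, \emph{The Green function for uniformly elliptic equations}, Manuscripta Math. \textbf{37} (1982), 303--342.

\bibitem{Ham} R.S. Hamilton, \emph{Three-manifolds with positive Ricci curvature}, J. Differential Geom. \textbf{17} (1982), 255--306.

\bibitem{Hein} H.-J. Hein, \emph{Complete Calabi--Yau metrics from $\mathbb P^2\#9\overline{\mathbb P}^2$}, arXiv:1003.2646.

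\bibitem{HT} J. Hu and X. Tu, \emph{A Liouville theorem for plurisubharmonic functions with periodic complex Monge--Amp\`ere measure}, arXiv:2610.40004.

\bibitem{KS} D. Kinderlehrer and G. Stampacchia, \emph{An Introduction to Variational Inequalities and Their Applications}, Academic Press, 1980.

\bibitem{NWXZ} W. Niu, Y. Wang, Y. Xu and J. Zhuge, \emph{Quantitative estimates in quasiperiodic elliptic homogenization with arbitrary frequencies}, arXiv:2611.39294.

\bibitem{Savin} O. Savin, \emph{Small perturbation solutions for elliptic equations}, Comm. Partial Differential Equations \textbf{32} (2007), 557--578.

\bibitem{SZ} Z. Shen and J. Zhuge, \emph{Approximate correctors and convergence rates in almost-periodic homogenization}, J. Math. Pures Appl. \textbf{110} (2018), 187--238.

\bibitem{Sz} G. Sz\'ekelyhidi, \emph{An Introduction to Extremal K\"ahler Metrics}, Grad. Stud. Math. \textbf{152}, Amer. Math. Soc., 2014.

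\bibitem{TY} G. Tian and S.-T. Yau, \emph{Complete K\"ahler manifolds with zero Ricci curvature, I, II}, J. Amer. Math. Soc. \textbf{3} (1990), 579--609; Invent. Math. \textbf{106} (1991), 27--60.

\bibitem{WangR} Y. Wang, \emph{On the $C^{2,\alpha}$ regularity of the complex Monge--Amp\`ere equations}, Math. Res. Lett. \textbf{19} (2012), 939--946.

\bibitem{WangL} Y. Wang, \emph{A Liouville theorem for the complex Monge--Amp\`ere equation}, preprint, 2013.

\bibitem{Yau} S.-T. Yau, \emph{On the Ricci curvature of a compact K\"ahler manifold and the complex Monge--Amp\`ere equation, I}, Comm. Pure Appl. Math. \textbf{31} (1978), 339--411.

\end{thebibliography}

\end{document}
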